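\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Sec}{Sec}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\PP}{\mathbf{\Pi}}

\begin{document}

\title[Spectrum of the curvature operator]
{The Spectrum of the Weil-Petersson Curvature Operator up to Universal Constants}
\author{Claude}
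\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a hyperbolic surface of genus $g$ with $n$ cusps, and let $N=3g-3+n$. We determine each of the $N^2$ nonzero eigenvalues of the Weil-Petersson curvature operator at $X$ up to a factor independent of $g$, $n$ and $X$. Their absolute values are comparable to the values of an explicit Poincar\'e series on the pairs of $N$ evenly distributed points of $X$. As applications, the eigenvalue closest to zero is comparable to the largest sectional curvature, and for $k>N$ the $k$-th eigenvalue is $O((N/k)^2)$, a rate attained by random surfaces of large genus.
\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a surface of genus $g$ with $n$ punctures such that $N=3g-3+n\geq 1$. We write $\Teich(S)$ for its Teichm\"uller space with the Weil-Petersson metric. This is a K\"ahler manifold of complex dimension $N$, whose complex structure we denote by $\J$. A point $X\in\Teich(S)$ is regarded as a complete hyperbolic surface $\Gamma\backslash\HH$ of finite area.

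Tromba \cite{Tromba} and Wolpert \cite{Wol86} computed the curvature tensor of $\Teich(S)$ and found that the sectional curvature is negative. Stronger forms of negativity are due to Schumacher \cite{Sch} and Liu-Sun-Yau \cite{LSY}. Wu \cite{Wu14} treated the \textsl{curvature operator}, the symmetric form on $\wedge^2T_X\Teich(S)$ given by $Q(V_1\wedge V_2,V_3\wedge V_4)=R(V_1,V_2,V_3,V_4)$. He proved for closed $S$ that $Q$ is non-positive and that its null space consists of the elements $B-\J B$, where $\J(V_1\wedge V_2)=\J V_1\wedge \J V_2$. What remains is the restriction of $-Q$ to the $\J$-invariant bivectors. We list its eigenvalues as
\[\lambda_1(X)\geq\lambda_2(X)\geq\dots\geq\lambda_{N^2}(X).\]
Wu's theorem says that these numbers are positive.

Much less is known about their size. Wolf and Wu \cite{WW} showed that $\lambda_1$ has a universal positive lower bound. On the thick part of $\Teich(S)$ they showed that $\lambda_1$ is bounded independently of $g$, and that $\lambda_k=O(1/g)$ when $k$ is at least a fixed fraction of $N^2$. They left open whether the $\ell^p$-norm of $Q$ is comparable to $g^{1/p}$ there. The most negative sectional curvature is estimated uniformly in the genus in \cite{BW,Wu23}. At the other extreme, Wolpert \cite{Wol19} bounded all sectional curvatures above by $-c\sigma^7$, where $\sigma$ is the product of the short geodesic lengths and $c>0$ depends on the topology. He expected that the exponent could be lowered to $3$.

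In this paper we determine all the $\lambda_k$, at every point of every such Teichm\"uller space, up to one universal factor. The answer involves the series
\[P(z,w)=\sum_{\gamma\in\Gamma}e^{-2d(z,\gamma w)},\]
which also appears in \cite{Wol19}, and a \textsl{balanced} configuration of $N$ points on $X$. Such a configuration has one point on each short geodesic. The other points form a net in the thick part, with $\frac{3}{4\pi}$ points per unit area, less half a point for each cusp and each side of a short geodesic. Definition \ref{bal} makes this precise in terms of the hyperbolic metric and a tolerance $L$.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. For any $(g,n)$ and any $X\in\Teich(S)$ there are points $p_1,\dots,p_N\in X$ such that, if $P_1\geq\dots\geq P_{N^2}$ are the numbers $P(p_i,p_j)$, $1\leq i,j\leq N$, in decreasing order, then
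\[C^{-1}P_k\leq\lambda_k(X)\leq CP_k\qquad\text{for all }1\leq k\leq N^2.\]
More precisely, every $X$ carries an $L_0$-balanced configuration, where $L_0$ is universal, and the estimate holds for every $L$-balanced configuration with $C$ depending only on $L$.
\end{theorem}

We write $a\lesssim b$ if $a\leq Cb$ with $C$ universal, and $a\asymp b$ if $a\lesssim b\lesssim a$. The case $k=N^2$ gives a quantitative form of Wu's theorem that is optimal at every point. It also shows that $Q$ is as negative as the sectional curvature allows.

\begin{theorem}\label{gap}
Let $p_1,\dots,p_N$ be $L_0$-balanced, and let $\Sec_{\max}(X)$ be the largest sectional curvature at $X$. Then
\[\inf_{A+\J A\neq0}\frac{-Q(A,A)}{|A+\J A|^2}\ \asymp\ \min_{i,j}P(p_i,p_j)\ \asymp\ -\Sec_{\max}(X).\]
\end{theorem}

In the second part of the paper we evaluate the numbers $P_k$. A primitive closed geodesic is \textsl{short} if its length is less than a small universal constant $\epsilon$, fixed in section \ref{pinch}.

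\begin{theorem}\label{decay}
Let $\ell_1\leq\dots\leq\ell_s$ be the lengths of the short geodesics of $X$.\\
(1) $\lambda_k\asymp1/\ell_k$ for $k\leq s$, and $\lambda_k\asymp1$ for $s<k\leq N$.\\
(2) $\lambda_k\lesssim(N/k)^2$ for $N<k\leq N^2$.\\
(3) Let $n=0$ and fix $0<\delta<1$. With Weil-Petersson probability tending to $1$ as $g\to\infty$, we have $\lambda_k\gtrsim\delta^2(N/k)^2$ for all $N<k\leq(1-\delta)N^2$.
\end{theorem}

So the bound $O(1/g)$ of \cite{WW} improves to the optimal $O(1/g^2)$, with no thickness assumption. The question about $\ell^p$-norms also has a positive answer.

\begin{corollary}\label{cor}
(1) For $p>\frac12$, the sum $\sum_k\lambda_k^p$ is comparable to $N+\sum_{k\leq s}\ell_k^{-p}$, with constants depending only on $p$.\\
(2) For closed surfaces of large genus,
\[g^{-2}(\log g)^{-50}\lesssim\sup_X\lambda_{N^2}(X)\asymp\sup_X|\Sec_{\max}(X)|\lesssim g^{-2}.\]
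\end{corollary}

We do not know whether the logarithmic factor can be removed.

If the constants may depend on the topology, the spectrum becomes a list of monomials in the lengths. Cut $X$ along its short geodesics into \textsl{pieces}. For a piece $Y$ of genus $g_Y$ with $n_Y$ boundary curves and cusps, put $N_Y=3g_Y-3+n_Y$. For a short geodesic $\alpha$, put $N_\alpha=1$. Form the graph whose vertices are the pieces and the short geodesics, each geodesic being joined to the pieces on its two sides. The weight of a simple path is the product of $\ell_\alpha^3$ over the geodesics $\alpha$ that are interior vertices and of $\ell_\alpha$ over those that are endpoints. For vertices $a\neq b$, let $\omega(a,b)$ be the largest weight of a path from $a$ to $b$. Put $\omega(Y,Y)=1$ and $\omega(\alpha,\alpha)=1/\ell_\alpha$.

\begin{theorem}\label{mono}
Up to factors depending only on $(g,n)$, the $\lambda_k(X)$ are the numbers $\omega(a,b)$, where each ordered pair $(a,b)$ is counted $N_aN_b$ times.
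\end{theorem}

In particular $\lambda_{N^2}\geq c(g,n)\sigma^3$, so the exponent expected by Wolpert holds for the whole curvature operator.

The proof starts from Wu's formula for $Q$, which makes $-Q$ comparable to a Toeplitz operator on $X\times X$ with symbol $P$. We count sections concentrated on the level sets of $P$ by comparing a trace with a Hilbert-Schmidt norm, an idea of Landau \cite{Landau}. The main difficulty is that the count must be exact, since consecutive eigenvalues can have an arbitrarily large ratio. We obtain it from a local Riemann-Roch formula on the pinched surface, whose error term is absorbed by moving the level a bounded amount. One step uses compactness, so $C$ is not explicit.

\subsection*{Plan of the paper.} Section \ref{np} collects estimates for $P$ and defines balanced configurations. Section \ref{form} compares $Q$ with the Toeplitz operator. In section \ref{pinch} we study the pinched surface and construct balanced configurations. Theorem \ref{main} is proved in section \ref{count}, and the other results in section \ref{appl}.

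\section{Notations and Preliminaries}\label{np}

\subsection{The Green function}
Let $D=-2(\Delta-2)^{-1}$, so that $0\leq D\leq1$ on $L^2(X)$. Its Green function is (see \cite{Wol19})
\begin{equation}\label{green}
G(z,w)=\sum_{\gamma\in\Gamma}\mathsf g(d(z,\gamma w)),\qquad \mathsf g(r)=\frac1\pi\Big(\cosh r\,\log\coth\frac r2-1\Big).
\end{equation}
The function $\mathsf g$ is positive, has a logarithmic singularity at $0$, and is comparable to $e^{-2r}$ for $r\geq\frac12$.

\begin{lemma}\label{P}
On any hyperbolic surface, and for any $R\geq0$:\\
(1) $P$ is symmetric, and $\log P$ is $2$-Lipschitz in each variable.\\
(2) $P\lesssim G$ everywhere, and $P\asymp G$ where $d(z,w)\geq\frac12$.\\
(3) $\int_{X\setminus B(z,R)}P(z,w)\,dA(w)\lesssim e^{-R}$.\\
(4) $\sum_{d(z,\gamma w)\geq R}e^{-2d(z,\gamma w)}\lesssim\iota^{-2}e^{-R}$, where $\iota=\min(1,\inj(w))$.
\end{lemma}

\begin{proof}
Parts (1) and (2) hold term by term, and (3) follows by unfolding the integral to $\HH$. For (4), bound each term by a multiple of the mean of $e^{-2d(z,\cdot)}$ over $B(\gamma w,\iota)$, and use that these balls are disjoint.
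\end{proof}

\subsection{The Bergman projection}
Let $\cL(X)$ be the Hilbert space of square integrable measurable quadratic differentials, and $\cH=\cH(X)$ its holomorphic subspace. Pointwise norms $|\cdot|$ are taken in the hyperbolic metric. The orthogonal projection $\Pi$ onto $\cH$ has the kernel (see \cite{Kra})
\begin{equation}\label{berg}
K(z,w)=\frac{12}\pi\sum_{\gamma\in\Gamma}\frac{\gamma'(z)^2}{(\gamma z-\overline w)^4}\,dz^2d\overline w^2 .
\end{equation}
The term of $\gamma$ has norm $\frac3{4\pi}\cosh^{-4}(d(\gamma z,w)/2)$, so $|K|\lesssim P$. We view $\cL(X)\otimes\overline{\cL(X)}$ as a space of sections over $X\times X$, and put $\PP=\Pi\otimes\overline\Pi$. The next lemma is an estimate of Agmon type.

\begin{lemma}\label{weight}
Let $W>0$ be a function on $X\times X$ such that $\log W$ is $2$-Lipschitz in each variable. Then $\iint W|\PP v|^2\lesssim\iint W|v|^2$ for all $v\in\cL(X)\otimes\overline{\cL(X)}$.
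\end{lemma}

\begin{proof}
It is enough to prove the same statement for $\Pi$ in one variable and apply it twice. We have $|\Pi v|\lesssim u$, where $u=D|v|$. Let $\varphi$ be a bounded $1$-Lipschitz function. Pairing $(2-\Delta)u=2|v|$ with $e^{2\varphi}u$ gives
\[\int|\nabla(e^\varphi u)|^2+\int(2-|\nabla\varphi|^2)e^{2\varphi}u^2=2\int e^{2\varphi}u|v|.\]
Hence $\|e^\varphi u\|\leq2\|e^\varphi v\|$. Now let $\varphi$ run through the truncations of $\frac12\log W$.
\end{proof}

\subsection{Balanced configurations}
Let $\epsilon\leq\frac1{100}$. On each side of a short geodesic of length $\ell$ there is a cylinder with conformal coordinate $\zeta=x+\ii y$, $x\in\mathbb R/\mathbb Z$, on which the metric is $\rho|d\zeta|$ with
\[\rho=\frac{\ell}{\sin\ell y},\qquad\frac12<y\leq\frac\pi{2\ell}.\]
At each cusp there is a cylinder $y>\frac12$ with $\rho=1/y$. By the collar lemma \cite{Buser}, these cylinders have disjoint interiors.

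A piece $Y$ is a surface with geodesic boundary, and we denote its path metric by $d_Y$. Its \textsl{ends} are the sets $\{y>1\}$. We write $Y^b$ for the complement in $Y$ of the sets $\{y>b\}$, and call the compact connected set $Y^1$ the \textsl{core}. A Borel set $Z\subset Y$ is \textsl{admissible} if each end is contained in $Z$ or disjoint from it. Its frontier $\Fr Z$ in $Y$ then lies in the core. Let $e(Z)$ be the number of ends in $Z$, let $\per(Z)$ be the least number of unit balls of $Y$ that cover $\Fr Z$, and put
\[\xi(Z)=\frac3{4\pi}\Area(Z)-\frac12e(Z).\]
Note that $\per(Y)=0$, and that $\xi(Y)=N_Y$ by Gauss-Bonnet.

\begin{definition}\label{bal}
Let $L\geq1$. A finite set $\{p_i\}\subset X$ is $L$-balanced if each short geodesic contains exactly one of its points, the other points lie in the cores, and for every piece $Y$:\\
(1) the points in $Y^1$ are $1/L$-separated for $d_Y$, and they are $L$-dense in $Y^1$ if $N_Y>0$;\\
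(2) $\big|\#\{i:p_i\in Z\cap Y^1\}-\xi(Z)\big|\leq L\per(Z)$ for every admissible $Z\subset Y$.
\end{definition}

Taking $Z=Y$ shows that $Y^1$ contains $N_Y$ points. So there are $N$ points in all.

\subsection{The curvature tensor}
Let $\phi_1,\dots,\phi_N$ be an orthonormal basis of $\cH$, and let $\mu_i=\overline{\phi_i}/\rho^2$ be the corresponding harmonic Beltrami differentials. A real tangent vector with $(1,0)$-part $\sum u_i\mu_i$ has squared length $2\sum|u_i|^2$. Other normalizations change only the universal constants.

\begin{theorem}[\cite{Tromba,Wol86}]\label{TW}
$R_{i\overline jk\overline l}=\int_XD(\mu_i\overline{\mu_j})\,\mu_k\overline{\mu_l}\,dA+\int_XD(\mu_i\overline{\mu_l})\,\mu_k\overline{\mu_j}\,dA$.
\end{theorem}

\section{The curvature operator on $\cH\otimes\overline\cH$}\label{form}

For real tangent vectors $u,v$, put $a_{ij}(u\wedge v)=\ii(u_i\overline{v_j}-v_i\overline{u_j})$. Extending linearly, we attach to each bivector $A$ a Hermitian matrix $(a_{ij})$ and a section
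\[F_A(z,w)=\sum_{i,j}a_{ij}\,\phi_j(z)\overline{\phi_i(w)}\ \in\cH\otimes\overline\cH.\]
Clearly $F_{\J A}=F_A$, so $F_A$ depends only on $A^+=\frac12(A+\J A)$. Let $e_i$ be the unit vector in the direction $\mu_i$. The bivectors $e_i\wedge\J e_i$, together with $\sqrt2(e_i\wedge e_j)^+$ and $\sqrt2(e_i\wedge\J e_j)^+$ for $i<j$, are sent to an orthonormal basis of the Hermitian matrices. Hence $A\mapsto F_A$ is an isometry from the $\J$-invariant bivectors onto the real form $\{F(z,w)=\overline{F(w,z)}\}$ of $\cH\otimes\overline\cH$.

For $F\in\cH\otimes\overline\cH$, let $f$ be the function $F(z,z)/\rho^4$, and put
\[q(F)=\int_XD(f)\overline f\,dA+\iint_{X\times X}G|F|^2\,dA\,dA.\]
The identity below is a rewriting of \cite[Proposition 4.3]{Wu14}.

\begin{proposition}\label{toep}
We have $Q(A,A)=-q(F_A)$, and $\lambda_1,\dots,\lambda_{N^2}$ are the eigenvalues of the Hermitian form $q$ on $\cH\otimes\overline\cH$. Moreover,
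\[q(F)\asymp\iint_{X\times X}P|F|^2\,dA\,dA.\]
\end{proposition}

\begin{proof}
The K\"ahler symmetries give $Q(A,A)=-\sum R_{i\overline jk\overline l}\,a_{ij}a_{kl}$. By theorem \ref{TW}, this sum equals $\int D(f)f+\iint G(z,w)F_A(z,w)F_A(w,z)=q(F_A)$. Since $G$ is symmetric, $q$ is invariant under $F(z,w)\mapsto\overline{F(w,z)}$. So it has the same eigenvalues as its restriction to the real form.

The lower bound for $q$ follows from $D\geq0$ and $G\gtrsim P$. For the upper bound, lift $F$ to $\HH\times\HH$ and fix $z$. The mean value inequality in $w$ gives
\[\sup_{B(z,1)}|F(z,\cdot)|^2\lesssim\int_{B(z,2)}|F(z,\cdot)|^2\lesssim\int_XP(z,\cdot)|F(z,\cdot)|^2.\]
This bounds $|f(z)|^2$. It also bounds the part of $\int_\HH\mathsf g(d(z,\cdot))|F(z,\cdot)|^2$ over $B(z,1)$, because $\mathsf g$ is integrable there. Outside $B(z,1)$ we use $\mathsf g(r)\lesssim e^{-2r}$. Integrating in $z$ and using $D\leq1$ finishes the proof.
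\end{proof}

\section{Quadratic differentials on the pinched surface}\label{pinch}

\subsection{Pinching}
For a piece $Y$, let $\hat Y$ be the punctured Riemann surface obtained by prolonging each end to $y<\infty$. Objects that belong to its complete hyperbolic metric $\hat\rho$ carry a hat. An admissible set $Z$ extends to $\hat Z\subset\hat Y$ by prolonging the ends it contains. The following comparison uses a grafted metric, as in \cite{Wol90}.

\begin{lemma}\label{graft}
If $\epsilon$ is small, then $\hat\rho\asymp\rho$ on $Y$, and $\hat\rho\asymp1/y$ for $y\geq1$. The constants do not depend on $\epsilon$.
\end{lemma}

\begin{proof}
Fix a cutoff $\chi(y)$ equal to $1$ for $y\leq1$ and to $0$ for $y\geq2$. Let $\rho'=\rho$ on the core and the cusps of $Y$, and $\rho'=y^{-1}(\ell y/\sin\ell y)^{\chi(y)}$ on the prolonged ends. Its curvature is $-1+O(\epsilon^2)$, so it lies in $[-2,-\frac12]$. The function $\log(\hat\rho/\rho')$ tends to $0$ at the punctures, and the maximum principle applied to the curvature equation gives $\frac12\leq(\hat\rho/\rho')^2\leq2$. Finally, $1\leq y\rho\leq\frac\pi2$ on the ends of $Y$.
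\end{proof}

Define orthogonal sums, with one unit vector $e_\alpha$ for each short geodesic:
\[\hat\cL=\bigoplus_{N_Y>0}\cL(\hat Y)\oplus\bigoplus_\alpha\mathbb Ce_\alpha,\qquad\hat\cH=\bigoplus_{N_Y>0}\cH(\hat Y)\oplus\bigoplus_\alpha\mathbb Ce_\alpha.\]
Let $\hat\Pi$ be the orthogonal projection of $\hat\cL$ onto $\hat\cH$.

Let $b\geq2$. Choose cutoffs with uniformly bounded gradients as follows. The function $\chi_Y$ equals $1$ on $Y^b$ and $0$ outside $Y^{2b}$. The function $\chi_\alpha$ depends on the signed distance $r$ to $\alpha$, and equals $1$ for $|r|\leq b$ and $0$ for $|r|\geq b+1$. If $\epsilon$ is small in terms of $b$, all these functions have disjoint supports. Define $\Phi:\hat\cL\to\cL(X)$ by
\[\Phi\psi=\chi_Y\psi\quad(\psi\in\cL(\hat Y)),\qquad\Phi e_\alpha=\ell_\alpha^{3/2}\chi_\alpha\,d\zeta^2,\]
where $\zeta$ is continued across $\alpha$. The next statement is a version, uniform in the topology, of the familiar splitting of $\cH$ near a noded surface \cite{Masur}.

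\begin{proposition}\label{transfer}
For suitable universal $b$ and $\epsilon$, we have $\|\Phi\|\lesssim1$, and $\|\Pi\Phi\psi\|\gtrsim\|\psi\|$ for all $\psi\in\hat\cH$.
\end{proposition}

\begin{proof}
In this proof the constants are independent of $b$ and $\epsilon$. Near $\alpha$ we have $\rho=\ell_\alpha\cosh r$, so $\|\Phi e_\alpha\|^2=\int\chi_\alpha^2\cosh^{-3}r\,dr\asymp1$ and $\|\overline\partial\Phi e_\alpha\|^2\lesssim e^{-3b}$. With lemma \ref{graft} this gives $\|\Phi\|\lesssim1$.

On an end, an element of $\cH(\hat Y)$ has the form $\sum_{m\geq1}c_me^{2\pi\ii m\zeta}d\zeta^2$. Its squared norm over a band in $y$ is comparable to $\int\sum|c_m|^2e^{-4\pi my}y^2dy$. So its squared norm over $\{y>b\}$ is $O(e^{-3b})$ times that over $\{1<y<2\}$. Since the supports are disjoint, for large $b$ and all $\psi\in\hat\cH$ we get
\[\|\Phi\psi\|\asymp\|\psi\|,\qquad\|\overline\partial\Phi\psi\|^2\lesssim e^{-3b}\|\psi\|^2.\]
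The canonical bundle of $X$ has constant positive curvature, so H\"ormander's $L^2$ estimate \cite[Chapter VIII]{Dem} gives $\|v-\Pi v\|\lesssim\|\overline\partial v\|$ for compactly supported smooth quadratic differentials $v$. Apply this to $v=\Phi\psi$, choose $b$ large, and then choose $\epsilon$ small.
\end{proof}

From now on $b$ and $\epsilon$ are fixed. We record three consequences of lemma \ref{graft}.

First, the injectivity radius of $X$ is $\gtrsim1$ on $Y^3$, so that of $\hat Y$ is $\gtrsim1$ on $Y^2$. Every closed geodesic of $\hat Y$ meets $Y^1$, and hence has length $\gtrsim1$.

Second, $\hat d\asymp d_Y$ on $Y^2$. Indeed, an excursion of a path from $y=2$ beyond $y=3$ can be replaced by an arc of the circle $y=2$.

Third, $|\hat K|\lesssim1$ on $\hat Y\times\hat Y$. To see this, put $\kappa(z)=|\hat K(z,z)|$, so that $|\hat K(z,w)|^2\leq\kappa(z)\kappa(w)$. On $Y^1$ we have $\kappa\lesssim1$ by lemma \ref{P}(4). On an end, $e^{4\pi y}\hat\rho^4\kappa$ is a sum of squared moduli of holomorphic functions of $e^{2\pi\ii\zeta}$ on a disk. The maximum principle then gives $\kappa\lesssim y^4e^{-4\pi y}$.

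\subsection{A local Riemann-Roch formula}
Let $\beta=\kappa\,d\hat A$. This is a measure on $\hat Y$ of total mass $\dim\cH(\hat Y)=N_Y$.

\begin{proposition}\label{RR}
For every piece $Y$ and every admissible $Z\subset Y$,
\[|\beta(\hat Z)-\xi(Z)|\lesssim\per(Z),\qquad\int_{\hat Z}\int_{\hat Y\setminus\hat Z}|\hat K|^2\lesssim\per(Z).\]
\end{proposition}

\begin{proof}
Put $u=1_{\hat Z}\min(1,\hat d(\cdot,\Fr Z)/c_0)$, with $c_0$ small and universal. Then $u$ is Lipschitz, it equals $1_{\hat Z}$ outside a subset of $Y^2$ of area $O(\per Z)$, and $\int|\nabla u|\lesssim\per(Z)$ in either metric.

Write $\hat Y=\hat\Gamma\backslash\HH$. For $\gamma\neq1$ in $\hat\Gamma$, consider
\[\theta_\gamma=\frac{\gamma'(z)^2}{\gamma z-z}\Big(\frac{z-\overline z}{\gamma z-\overline z}\Big)^3dz.\]
Direct computation gives $\gamma_1^*\theta_\gamma=\theta_{\gamma_1^{-1}\gamma\gamma_1}$ and, with $r=d(z,\gamma z)$,
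\[d\theta_\gamma=\frac{3\ii}2\,\gamma'(z)^2\Big(\frac{z-\overline z}{\gamma z-\overline z}\Big)^4d\hat A,\qquad|\theta_\gamma|\asymp\frac1{\sinh(r/2)\cosh^3(r/2)}.\]
So $\theta=\sum_{\gamma\neq1}\theta_\gamma$ is a $1$-form on $\hat Y$. It is bounded on $Y^2$ by lemma \ref{P}(4), and (\ref{berg}) gives
\[\beta-\frac3{4\pi}d\hat A=\frac1{2\pi\ii}\,d\theta.\]

We compute the boundary term at a puncture. Normalize its stabilizer to be generated by $z\mapsto z+1$. On the horocycle $\Im z=t$, with $t$ large, the injectivity radius is comparable to $1/t$, and elements outside the stabilizer move points by at least $2\log t$. By lemma \ref{P}(4), these elements contribute $O(1)$ to $|\theta|$, and hence $O(1/t)$ to its integral. The stabilizer contributes to the integral over $0\leq\Re z\leq1$ the Riemann sum
\[\sum_{m\neq0}\frac1m\Big(1-\frac{\ii m}{2t}\Big)^{-3}\ \longrightarrow\ 2\ii\int_0^\infty\frac{3-x^2}{(1+x^2)^3}\,dx=\pi\ii\qquad(t\to\infty).\]
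The boundary orientation is the opposite one. Stokes' theorem for $u\theta$ therefore gives
\begin{equation}\label{stokes}
\int u\,d\beta=\frac3{4\pi}\int u\,d\hat A-\frac12e(Z)+O(\per Z).
\end{equation}

Next, $v=\log(\hat\rho/\rho)$ is bounded on $Y$ and satisfies $\Delta v=e^{2v}-1$. Hence $|\nabla v|\lesssim1$ on $Y^2$ by interior estimates. By Gauss-Bonnet, the area of a set $\{y>2\}$ in $Y$ is $-\int_0^1\partial_y\log\rho\,dx$, taken along $y=2$, and the same holds in $\hat Y$ with $\hat\rho$. When we integrate $u\Delta v$ by parts over $Y^2$, the boundary terms therefore cancel the differences of these areas. Thus
\[\int_{\hat Y}u\,d\hat A-\int_Yu\,dA=-\int_Y\nabla u\cdot\nabla v\,dA=O(\per Z).\]
Together with (\ref{stokes}), this proves the first estimate.

The double integral in the second estimate is at most
\[2\int|u-1_{\hat Z}|\,d\beta+\iint|\hat K(z,w)|^2|u(z)-u(w)|.\]
The first term is $O(\per Z)$. In the second we use $|\hat K|^2\lesssim|\hat K|\lesssim\hat P$ and unfold in polar coordinates around $z$. We bound $|u(z)-u(w)|$ by the integral of $|\nabla u|$ along the geodesic from $z$ to $w$. Since the geodesic flow preserves the Liouville measure, the result is at most a multiple of $\int_0^\infty re^{-2r}\sinh r\,dr\cdot\int|\nabla u|\lesssim\per(Z)$.
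\end{proof}

\begin{lemma}\label{nonzero}
For each $r>0$ there is $c(r)>0$ such that, if $N_Y>0$ and $B\subset\hat Y$ is a ball of radius $r$ centered in $Y^1$, then $\beta(B)\geq\int_B\int_B|\hat K|^2\geq c(r)$.
\end{lemma}

\begin{proof}
The first inequality follows from $\int|\hat K(z,\cdot)|^2=\kappa(z)$. For the second, we may assume that $r$ is less than the lower bound for the injectivity radius. Suppose that the double integral tends to $0$ along a sequence $\hat Y_m=\Gamma_m\backslash\HH$, with the centers lifted to a fixed point of $\HH$. A subsequence of $\Gamma_m$ converges geometrically to a torsion-free Fuchsian group $\Gamma_\infty$, possibly elementary. By lemma \ref{P}(4), the series (\ref{berg}) for $\Gamma_m$ converge locally uniformly to the series for $\Gamma_\infty$. The limit vanishes on an open set, hence identically.

This series reproduces every bounded holomorphic quadratic differential on $\Gamma_\infty\backslash\HH$ \cite{Kra}, so all of them are zero. The space of such differentials has the dimension of the Teichm\"uller space of the surface, and this dimension is zero only for the thrice-punctured sphere \cite{Gar}. Thus $\Gamma_\infty$ has coarea $2\pi$ and is generated by two parabolics $\gamma_1,\gamma_2$ with parabolic product.

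Approximate $\gamma_1$ and $\gamma_2$ by elements of $\Gamma_m$. The closed geodesics of $\hat Y_m$ have length $\gtrsim1$, so for large $m$ these two elements and their product are parabolic. They do not commute, so they generate a group of coarea $2\pi$. Then $\hat Y_m$ is a thrice-punctured sphere, contrary to $N_{Y_m}>0$.
\end{proof}

\subsection{Existence of balanced configurations}\label{cells}
Let $R\geq1$, and let $\{x_a\}\subset Y^1$ be $1/R$-separated and $R$-dense in $Y^1$. Assign each point of $Y^1$ to the nearest $x_a$, taking the least index in case of a tie. Assign each end to the same $x_a$ as one of the points of its circle $y=1$. This divides $Y$ into admissible \textsl{cells} $Z_a$. Join two indices by an edge if the closures of their cells meet. For a set $U$ of vertices of a graph, let $\partial U$ be the set of edges with exactly one endpoint in $U$. The following hold with constants depending only on $R$.

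\begin{itemize}
\item[(C1)] The graph is connected and has bounded degree. Adjacent centers are at distance at most $2R+2$.
\item[(C2)] $\hat Z_a$ has bounded area and contains a ball of radius $\gtrsim1$ lying in $Y^1$.
\item[(C3)] $\per(\bigcup_{a\in U}Z_a)\lesssim|\partial U|$.
\item[(C4)] A path of length at most $1$ in $\hat Y$ meets boundedly many $\hat Z_a$.
\end{itemize}

Indeed, $\overline{Z_a}\cap Y^1$ lies within distance $R+1$ of $x_a$, and closures of distinct cells meet only in $Y^1$. By comparison of areas, a ball of bounded radius meets boundedly many centers and boundedly many circles $y=1$. For $x\in Y^1$ and $r\leq\frac12$, the set $Y^1\cap B(x,r)$ contains a ball of radius $\gtrsim r$, because the bands $\frac12<y\leq1$ lie in $Y^1$. These remarks give (C1), (C2) and (C4). For (C3), note that every frontier point lies in the closures of a cell in $U$ and of a cell not in $U$.

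\begin{proposition}\label{exist}
There is a universal $L_0$ such that every $X$ carries an $L_0$-balanced configuration.
\end{proposition}

\begin{proof}
We treat each piece separately. If $N_Y=0$, then $\beta=0$, and the empty set works by proposition \ref{RR}. Let $N_Y>0$. Take a maximal $R$-separated set $\{x_a\}$ in $Y^1$, and put $\beta_a=\beta(\hat Z_a)$. If there is only one cell, then $\beta_a=N_Y\geq1$. Otherwise the connected set $Y^1$ contains points at every distance up to $R$ from $x_a$. Then $Z_a$ contains $\gtrsim R$ disjoint balls of a universal radius that lie in $Y^1$. By lemma \ref{nonzero}, we can fix a universal $R\geq 2$ such that $1\leq\beta_a\lesssim1$ for all $a$.

Take a closed walk that traverses each edge of a spanning tree twice, and number the cells in the order of first visit. Put
\[n_a=\lfloor\beta_1+\dots+\beta_a\rfloor-\lfloor\beta_1+\dots+\beta_{a-1}\rfloor,\]
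so that $1\leq n_a\lesssim1$. Place $n_a$ uniformly separated points in $Y^1\cap B(x_a,\frac12)$. Condition (1) of definition \ref{bal} then holds. The partial sums of $n_a-\beta_a$ lie in $(-1,0]$, and the total sum is $0$. Summation by parts gives, for any set $U$ of indices,
\begin{equation}\label{round}
\Big|\sum_{a\in U}(n_a-\beta_a)\Big|\leq\sum_a|1_U(a)-1_U(a+1)|\leq2|\partial U|,
\end{equation}
where the middle sum runs over pairs of consecutive indices.

Let $Z$ be admissible, and put $U=\{a:x_a\in Z\}$. There are $O(\per Z)$ indices $a$ for which $\Fr Z$ meets $B(x_a,2R+3)$. For any other index, the cell $Z_a$ and the adjacent centers lie in $Z$ if $a\in U$, and outside $Z$ if $a\notin U$. Hence $|\partial U|\lesssim\per(Z)$, and
\[\#\{i:p_i\in Z\cap Y^1\}-\beta(\hat Z)=\sum_{a\in U}(n_a-\beta_a)+O(\per Z).\]
Condition (2) now follows from (\ref{round}) and proposition \ref{RR}.
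\end{proof}

\section{Eigenvalues of the curvature operator}\label{count}

Fix an $L$-balanced configuration $p_1,\dots,p_N$. In this section the constants may depend on $L$. In each piece with $N_Y>0$ the points define cells and a graph, as in section \ref{cells}. Taking the points on short geodesics as isolated vertices, we get a graph on $I=\{1,\dots,N\}$.

Let $E_i$ be the projection of $\hat\cL$ given by multiplication by $1_{\hat Z_i}$, or the projection onto $\mathbb Ce_\alpha$ if $p_i\in\alpha$. Then $\sum E_i=1$. Every element in the range of $\Phi E_i$ is supported within bounded distance of $p_i$. On $\hat\cH$ put
\[T_i=\hat\Pi E_i\hat\Pi,\qquad\beta_i=\tr T_i,\qquad k_{ij}=\tr(T_iT_j)\geq0.\]
Then $\sum_jk_{ij}=\beta_i$.

\begin{lemma}\label{one}
For all $i\in I$, $U\subset I$ and $u\in\mathbb R^I$:\\
(1) $1\lesssim k_{ii}\leq\beta_i\lesssim1$.\\
(2) $|\sum_{i\in U}(\beta_i-1)|\lesssim|\partial U|$ and $\sum_{i\in U,j\notin U}k_{ij}\lesssim|\partial U|$.\\
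(3) If $|u_i-u_j|\leq1$ along every edge, then $\|[\hat\Pi,\sum u_iE_i]\|\lesssim1$.
\end{lemma}

\begin{proof}
All the operators preserve the summands of $\hat\cL$, and the statements are trivial on $\mathbb Ce_\alpha$. In a piece we have $\beta_i=\beta(\hat Z_i)$ and $k_{ij}=\int_{\hat Z_i}\int_{\hat Z_j}|\hat K|^2$. So (1) follows from (C2) and lemma \ref{nonzero}. Part (2) follows from proposition \ref{RR}, definition \ref{bal} and (C3). In (3), the kernel of the commutator is $O((1+\hat d)\hat P)$ by (C4). Its row and column integrals are bounded, so Schur's test applies.
\end{proof}

We give $I\times I$ the product graph structure, in which an edge changes one coordinate along an edge of $I$. For $\Omega\subset I\times I$ put
\[E_\Omega=\sum_{(i,j)\in\Omega}E_i\otimes\overline{E_j},\qquad T_\Omega=\sum_{(i,j)\in\Omega}T_i\otimes\overline{T_j}.\]
Thus $T_\Omega$ is the compression of the projection $E_\Omega$ to $\hat\cH\otimes\overline{\hat\cH}$, and $0\leq T_\Omega\leq1$.

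\begin{lemma}\label{two}
There are constants $\tau,c_1\in(0,\frac12]$ and $C_1$ such that, whenever $\Omega'\subset\Omega\subset I\times I$, the number of eigenvalues of $T_\Omega$ greater than $\tau$ is at least
\[|\Omega'|-C_1|\partial\Omega'|+c_1|\Omega\setminus\Omega'|.\]
\end{lemma}

\begin{proof}
Write $\beta_i\beta_j-1=(\beta_i-1)\beta_j+(\beta_j-1)$, and apply lemma \ref{one} to the rows and columns of $\Omega'$. This gives $\tr T_{\Omega'}=|\Omega'|+O(|\partial\Omega'|)$. Next,
\[\tr(T_{\Omega'}-T_{\Omega'}^2)=\frac12\sum_{i,i',j,j'}k_{ii'}k_{jj'}\,|1_{\Omega'}(i,j)-1_{\Omega'}(i',j')|.\]
Insert $1_{\Omega'}(i',j)$ by the triangle inequality. In the first resulting sum, the sum over $j'$ produces the bounded factor $\beta_j$, and lemma \ref{one}(2) applies for each $j$. The second sum is symmetric. Hence $\tr(T_{\Omega'}-T_{\Omega'}^2)\lesssim|\partial\Omega'|$.

By lemma \ref{one}(1), we can choose $\tau$ and $c_1$ with $k_{ii}k_{jj}-\tau\beta_i\beta_j\geq c_1$ for all $i,j$. Put
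\[f(x)=\frac{x^2-\tau x}{1-\tau}=x-\frac{x-x^2}{1-\tau}.\]
Then $\tr f(T_i\otimes\overline{T_j})\geq c_1$ and $\tr f(T_{\Omega'})\geq|\Omega'|-C_1|\partial\Omega'|$. For positive operators $T,T'$ we have $\tr(TT')\geq0$, and so $\tr f(T+T')\geq\tr f(T)+\tr f(T')$. Therefore $\tr f(T_\Omega)$ is at least the stated quantity. Finally, $f\leq0$ on $[0,\tau]$ and $f\leq1$ on $[\tau,1]$.
\end{proof}

We now remove the boundary term and return to $X$.

\begin{proposition}\label{loc}
Let $h:X\times X\to\mathbb R$ be $2$-Lipschitz in each variable, and let $t\in\mathbb R$. There is a subspace $V\subset\cL(X)\otimes\overline{\cL(X)}$ with
\[\dim V\geq\#\{(i,j):h(p_i,p_j)\geq t\}\]
such that every $v\in V$ is supported in $\{h\geq t-C\}$ and satisfies $\|v\|\leq C\|\PP v\|$. Here $C$ depends only on $L$.
\end{proposition}

\begin{proof}
Put $h_{ij}=h(p_i,p_j)$. Along an edge, $h_{ij}$ changes by at most $M=4L+4$. For integers $l\geq0$, let $\Omega_l=\{(i,j):h_{ij}\geq t-lM\}$.

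\textbf{Step 1: the dimension.} For $l\geq1$, every edge of $\partial\Omega_l$ has an endpoint in $\Omega_l\setminus\Omega_{l-1}$. Since the degree is bounded,
\[\sum_{l=1}^m|\partial\Omega_l|\lesssim|\Omega_m\setminus\Omega_0|,\]
with a constant independent of $m$. Fix $m$, depending only on $L$, so large that some $l\leq m$ satisfies $C_1|\partial\Omega_l|\leq c_1|\Omega_m\setminus\Omega_0|$. Let $\hat V$ be the span of the eigenvectors of $T_{\Omega_m}$ with eigenvalue greater than $\tau$. Lemma \ref{two} gives
\[\dim\hat V\geq|\Omega_l|-c_1|\Omega_m\setminus\Omega_0|+c_1|\Omega_m\setminus\Omega_l|=|\Omega_l|-c_1|\Omega_l\setminus\Omega_0|\geq|\Omega_0|.\]

\textbf{Step 2: concentration.} Put $\hat\PP=\hat\Pi\otimes\overline{\hat\Pi}$ and
\[H=\sum_{i,j}\max(t-mM-h_{ij},0)\,E_i\otimes\overline{E_j}.\]
The commutator $[H,\hat\Pi\otimes1]$ is an orthogonal sum, over $j$, of commutators covered by lemma \ref{one}(3). The same holds in the other variable, so $\|[H,\hat\PP]\|\lesssim1$. Any $\psi\in\hat V$ can be written as $\hat\PP E_{\Omega_m}\psi'$ with $\|\psi'\|\leq\|\psi\|/\tau$. Since $HE_{\Omega_m}=0$,
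\[\|H\psi\|=\|[H,\hat\PP]E_{\Omega_m}\psi'\|\lesssim\|\psi\|.\]
It follows that $\|\psi-E_{\Omega_{m+m'}}\psi\|\lesssim\|\psi\|/m'$ for every integer $m'\geq1$.

\textbf{Step 3: transfer.} For $\psi\in\hat V$ put $v=(\Phi\otimes\overline\Phi)E_{\Omega_{m+m'}}\psi$. By proposition \ref{transfer}, $\|v\|\lesssim\|\psi\|$, and the operator $\Pi\Phi\otimes\overline{\Pi\Phi}$ is bounded below on $\hat\cH\otimes\overline{\hat\cH}$. By step 2, we can fix $m'$ depending only on $L$ such that $\|\PP v\|\gtrsim\|\psi\|$. In particular $\psi\mapsto v$ is injective, and we let $V$ be its image. Each $v$ is supported within bounded distance of the points $(p_i,p_j)$ with $(i,j)\in\Omega_{m+m'}$, and $h\geq t-C$ there.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Balanced configurations exist by proposition \ref{exist}. Fix one, and fix $k$.

Apply proposition \ref{loc} with $h=-\log P$ and $t=-\log P_k$. Then $\PP V$ is a subspace of $\cH\otimes\overline\cH$ of dimension at least $N^2-k+1$. For $F=\PP v$ with $v\in V$, proposition \ref{toep} and lemma \ref{weight} give
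\[q(F)\lesssim\iint P|F|^2\lesssim\iint P|v|^2\lesssim P_k\|F\|^2.\]
By the min-max principle, $\lambda_k\lesssim P_k$.

Now apply proposition \ref{loc} with $h=\log P$ and $t=\log P_k$. This time $\PP V$ has dimension at least $k$. Lemma \ref{weight} with $W=1/P$ gives $\iint P^{-1}|F|^2\lesssim P_k^{-1}\|F\|^2$ for $F\in\PP V$. By the Cauchy-Schwarz inequality,
\[\|F\|^4\leq\iint P|F|^2\cdot\iint P^{-1}|F|^2\lesssim q(F)\,P_k^{-1}\|F\|^2.\]
By the min-max principle, $\lambda_k\gtrsim P_k$.
\end{proof}

\section{Applications}\label{appl}

In this section $p_1,\dots,p_N$ is an $L_0$-balanced configuration.

\subsection{The eigenvalue closest to zero}

\begin{proof}[Proof of theorem \ref{gap}]
The infimum equals $\lambda_{N^2}/4$, so the first comparison is part of theorem \ref{main}. For orthonormal $u,u'$ we have $|(u\wedge u')^+|^2=\frac12(1+\langle\J u,u'\rangle^2)$. Hence $-\Sec_{\max}\geq\lambda_{N^2}/2$.

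For the converse, apply proposition \ref{loc} with $h(z,w)=-d(z,p_i)$ and $t=0$. We get $v\neq0$ supported in $B(p_i,C)\times X$ with $\|v\|\lesssim\|\PP v\|\leq\|(\Pi\otimes1)v\|$. A multiple $v_i$ of a suitable slice $v(\cdot,w)$ is then supported in $B(p_i,C)$ and satisfies $\|v_i\|\lesssim\|\Pi v_i\|=1$. Put $\psi_i=\Pi v_i$. Given $i$ and $j$, possibly equal, choose a unimodular multiple of $\psi_j$ whose real tangent vector is orthogonal to that of $\psi_i$. The unit bivector $A$ of the plane they span satisfies
\[|F_A(z,w)|\leq|\psi_i(z)||\psi_j(w)|+|\psi_j(z)||\psi_i(w)|.\]
By proposition \ref{toep} and lemma \ref{weight},
\[-Q(A,A)\lesssim\iint P(z,w)|v_i(z)|^2|v_j(w)|^2\lesssim P(p_i,p_j).\qedhere\]
\end{proof}

\subsection{Decay of the eigenvalues}
Let $\alpha$ be a short geodesic of length $\ell$. In the coordinate $t=\sinh r$, the two sets $\{y\geq2\}$ at $\alpha$ form the cylinder $|t|\leq t_0=\cot2\ell$. For functions of $t$, the equation $\Delta u=2u$ reads $((1+t^2)u')'=2u$. It is solved by the positive increasing function $u_0(t)=1+t\arctan t+\frac\pi2t$, for which $u_0(t_0)\asymp1/\ell$ and $u_0(-t_0)\asymp\ell^2$. The solution
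\[\eta(t)=\frac{u_0(t_0)u_0(t)-u_0(-t_0)u_0(-t)}{u_0(t_0)^2-u_0(-t_0)^2}\]
increases from $0$ to $1$ across the cylinder. Its flux through the circle at $t$ is $\ell(1+t^2)\eta'(t)$. The Wronskian of $u_0(-t)$ and $u_0(t)$ is $\pi/(1+t^2)$, and we find
\begin{equation}\label{eta}
\eta(0)\asymp\ell,\qquad\ell(1+t_0^2)\eta'(-t_0)\asymp\ell^3,\qquad\ell(1+t_0^2)\eta'(t_0)\asymp1.
\end{equation}
The factors $\ell$ and $\ell^3$ are the propagation rates found in \cite{Wol19}.

\begin{lemma}\label{collar}
Let $p\in\alpha$, and let $p^\pm$ be points of the two circles $y=1$ at $\alpha$. Then $P(p,p)\asymp1/\ell$. For $z$ outside the two ends at $\alpha$,
\[P(p,z)\asymp\ell\,\big(P(p^+,z)+P(p^-,z)\big).\]
\end{lemma}

\begin{proof}
The powers of $\alpha$ contribute $\coth\ell$ to $P(p,p)$. All other elements move the lift of $p$ by at least $2\log(1/\ell)$, so they contribute $O(1)$ by lemma \ref{P}(4). The averages of $G(\cdot,z)$ over circles solve the equation above. So the average at $t=0$ is $\eta(0)$ times the sum of the averages at $\pm t_0$. Now use (\ref{eta}) and lemma \ref{P}(1),(2).
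\end{proof}

\begin{proof}[Proof of theorem \ref{decay}]
(1) If $p_i$ lies on a short geodesic, choose $p_i^\pm$ as in lemma \ref{collar}. Otherwise put $p_i^\pm=p_i$. All these points lie in cores, so lemmas \ref{collar} and \ref{P}(4) give
\begin{equation}\label{proxy}
P(p_i,p_j)\lesssim\max P(p_i^\pm,p_j^\pm)\lesssim1\qquad(i\neq j),
\end{equation}
where the maximum is over all choices of signs. The diagonal value $P(p_i,p_i)$ is comparable to $1/\ell_\alpha$ if $p_i\in\alpha$, and to $1$ otherwise. This proves (1), and shows that $P_k\lesssim1$ for $k>N$.

(2) A unit ball of $X$ contains boundedly many of the points $p_j^\pm$, and the unit ball around each of them has area $\gtrsim1$. Fix $z\in X$ and $R\geq0$. Then $O(e^R)$ of these points lie in $B(z,R)$. By lemma \ref{P}(1),(3), the sum of $P(z,\cdot)$ over the others is $O(e^{-R})$. So only $O(e^R)$ of the points satisfy $P(z,p_j^\pm)\geq e^{-2R}$. By (\ref{proxy}), for $0<t\leq1$ there are $O(Nt^{-1/2})$ pairs with $P(p_i,p_j)\geq t$. Taking $t=\min(P_k,1)$ gives (2).

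(3) With probability tending to $1$, the first positive Laplace eigenvalue of $X$ is at least $\frac14-O(g^{-c})$ for some $c>0$, by Hide-Macera-Thomas \cite[Theorem 1.1]{HMT}. The number $s$ converges in distribution to a Poisson variable, by Mirzakhani-Petri \cite{MP}. So we may assume that $g$ is large, that this eigenvalue is at least $\frac14-(\log g)^{-2}$, and that $s\leq\sqrt g$. No piece $Y$ is then a pair of pants. Otherwise the test function equal to $\min(1,d(\cdot,\partial Y))$ on $Y$ and to $0$ elsewhere would give a positive eigenvalue at most $4\epsilon$.

We estimate areas of balls by a variance argument of the kind used in \cite{GK}. Let $\varphi_j$ be an orthonormal basis of real eigenfunctions with eigenvalues $\frac14+r_j^2$, where $r_0=\ii/2$. Let $\Psi$ be the Fourier transform of a fixed even smooth probability density supported in $[-1,1]$. For $z$ in a core and $0\leq R\leq3\log g$, put
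\[u=\sum_j\cos(Rr_j)\Psi(r_j)\varphi_j(z)\varphi_j.\]
By finite propagation speed, $u$ vanishes outside $B=B(z,R+1)$. Its integral is $m=\cosh(R/2)\Psi(\ii/2)\asymp e^{R/2}$. For $j\geq1$ we have $|\cos(Rr_j)|\lesssim1$, so
\[\Big\|u-\frac m{\Area(X)}\Big\|^2\lesssim\sum_j\frac{\varphi_j(z)^2}{(\frac94+r_j^2)^2}=\frac14\int G(z,\cdot)^2\lesssim1.\]
The last bound follows from (\ref{green}) and lemma \ref{P}(3),(4). Restricting this estimate to $X\setminus B$, and using $m^2\leq\Area(B)\|u\|^2$, we get
\[\Area(X\setminus B)\lesssim N^2e^{-R},\qquad\Area(B)\gtrsim\min(N,e^R).\]

The first inequality shows that $O(N^2e^{-R})$ of the points $p_j$ in cores are farther than $R+2$ from $z$. The second shows that $\gtrsim\min(N,e^R)$ of them are within $R+C$ of $z$. Here we use that the points are $L_0$-dense in every core, and that each collar met by $B$ has bounded area and has a circle $y=1$ that meets $B$.

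Now let $z$ run over the $N-s$ points $p_i$ in cores, and use $P\geq e^{-2d}$. Let $c_2$ be a small and $C_2$ a large universal constant. If $N<k\leq c_2N^2$, take $e^R=C_2k/N$. Then at least $k$ pairs are within distance $R+C$, so $P_k\gtrsim(N/k)^2$. If $c_2N^2<k\leq(1-\delta)N^2$, take $e^R=C_2N/\delta$. Then at most $\frac\delta2N^2+2sN\leq\delta N^2$ pairs are farther apart than $R+2$. So $P_k\gtrsim\delta^2N^{-2}\gtrsim\delta^2(N/k)^2$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
Part (1) follows from theorem \ref{decay}(1),(2), because $\sum_{k>N}(N/k)^{2p}\leq N/(2p-1)$. In part (2), the comparison is theorem \ref{gap}, and the upper bound is theorem \ref{decay}(2). Theorem \ref{main} gives $\lambda_{N^2}(X)\gtrsim e^{-2\operatorname{diam}X}$. By Mathien-Petri \cite{MaP}, some closed surface of genus $g$ has diameter at most $\log g+25\log\log g+O(1)$. This gives the lower bound.
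\end{proof}

\subsection{Fixed topological type}

\begin{proof}[Proof of theorem \ref{mono}]
Here the constants may depend on $(g,n)$, so the cores have bounded diameter. Fix $z$ in the core of a piece $Y_0$. For each piece $Y$, let $u_Y$ be the value of $P(z,\cdot)$ at some point of $Y^1$. The choice of the point changes $u_Y$ by a bounded factor, and $u_{Y_0}\asymp1$. By theorem \ref{main} and lemma \ref{collar}, it suffices to show that $u_Y\asymp\omega(Y_0,Y)$.

Let $\mathcal S$ be a nonempty set of pieces not containing $Y_0$. Call a short geodesic $\alpha$ a boundary geodesic if it joins a piece in $\mathcal S$ to a piece $Y_\alpha\notin\mathcal S$. Let $f=1$ on the pieces in $\mathcal S$ and $f=0$ on the others, except that $f$ interpolates by $\eta$ across the cylinder $|t|\leq t_0$ of each boundary geodesic. Then $(2-\Delta)f=m_+-m_-$, with positive measures $m_\pm$ described by (\ref{eta}). The measure $m_+$ consists of $2\,dA$ on $\{f=1\}$ and of bounded masses on the circles where $\eta=1$. The measure $m_-$ has mass comparable to $\ell_\alpha^3$ on each circle where $\eta=0$.

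Since $f$ vanishes on $B(z,\frac12)$, we have $\int G(z,\cdot)\,dm_+=\int G(z,\cdot)\,dm_-$. On the cusps and collars contained in $\{f=1\}$, the function $G(z,\cdot)$ is bounded and subharmonic, so it is at most its maximum on the adjacent cores. Hence
\begin{equation}\label{cut}
\max_{Y\in\mathcal S}u_Y\asymp\max_\alpha\ell_\alpha^3u_{Y_\alpha},
\end{equation}
where $\alpha$ runs over the boundary geodesics.

Applying (\ref{cut}) to single pieces along a path of largest weight gives $u_Y\gtrsim\omega(Y_0,Y)$. For the converse, list the pieces as $Y_0,Y_1,\dots$ in decreasing order of $\omega(Y_0,\cdot)$. Suppose that $u_{Y_j}\lesssim\omega(Y_0,Y_j)$ for $j<m$, and take $\mathcal S=\{Y_j:j\geq m\}$. Then
\[u_{Y_m}\lesssim\max_\alpha\ell_\alpha^3\,\omega(Y_0,Y_\alpha)\leq\max_{Y\in\mathcal S}\omega(Y_0,Y)=\omega(Y_0,Y_m).\]
This completes the induction.
\end{proof}

\begin{thebibliography}{99}

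\bibitem{BW} M. Bridgeman and Y. Wu, \emph{Uniform bounds on harmonic Beltrami differentials and Weil-Petersson curvatures}, J. Reine Angew. Math. 770 (2021).

\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, 2012.

\bibitem{Gar} F. Gardiner, \emph{Teichm\"uller theory and quadratic differentials}, Wiley, 1987.

\bibitem{GK} K. Golubev and A. Kamber, \emph{Cutoff on hyperbolic surfaces}, Geom. Dedicata 203 (2019).

\bibitem{HMT} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for Weil-Petersson random surfaces}, arXiv:2508.14874.

\bibitem{Kra} I. Kra, \emph{Automorphic forms and Kleinian groups}, Benjamin, 1972.

\bibitem{Landau} H. J. Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. 117 (1967).

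\bibitem{LSY} K. Liu, X. Sun and S.-T. Yau, \emph{Good geometry on the curve moduli}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{Masur} H. Masur, \emph{Extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

\bibitem{MaP} J. Mathien and B. Petri, \emph{A sharper bound on the minimal possible diameter of a closed hyperbolic surface}, arXiv:2605.02686.

\bibitem{MP} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem{Sch} G. Schumacher, \emph{Harmonic maps of the moduli space of compact Riemann surfaces}, Math. Ann. 275 (1986).

\bibitem{Tromba} A. J. Tromba, \emph{On a natural algebraic affine connection on the space of almost complex structures and the curvature of Teichm\"uller space with respect to its Weil-Petersson metric}, Manuscripta Math. 56 (1986).

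\bibitem{WW} M. Wolf and Y. Wu, \emph{Uniform bounds for Weil-Petersson curvatures}, Proc. Lond. Math. Soc. 117 (2018); arXiv:1501.03245.

\bibitem{Wol86} S. A. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem{Wol90} S. A. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. 31 (1990).

\bibitem{Wol19} S. A. Wolpert, \emph{The vanishing rate of Weil-Petersson sectional curvatures}, arXiv:1908.09859.

\bibitem{Wu14} Y. Wu, \emph{The Riemannian sectional curvature operator of the Weil-Petersson metric and its application}, J. Differential Geom. 96 (2014); arXiv:1501.02875.

\bibitem{Wu23} Y. Wu, \emph{Systole functions and Weil-Petersson geometry}, arXiv:2307.06035.

\end{thebibliography}

\end{document}
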